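\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\vp}{\varphi}
\newcommand{\pair}[1]{\langle V,#1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[One-sided Sobolev multipliers]{One-sided Sobolev multipliers and the negative spectrum of Schr\"odinger operators of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize, up to a coupling constant, the real distributions $V$ on an open subset of $\RR^n$ for which $(-\Delta)^\alpha-V$ is bounded from below. The order $\alpha>0$ is arbitrary and $V$ may change sign. The criterion is a Riccati inequality for matrices of fixed size indexed by dyadic cubes. The associated recursion also gives two-sided estimates for all the negative eigenvalues. The main tool, which takes the place of the maximum principle, is an exact representation of certain splines as sums of squares of Sobolev functions.
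\end{abstract}

\maketitle

\section{Introduction}

Let $\alpha>0$ and let $\Om$ be an open subset of $\RR^n$, $n\geq 1$. For $\tau\geq 0$ and a real function $u$ on $\RR^n$ we put
$$E_\tau(u)=\|(-\Delta)^{\alpha/2}u\|_{L^2(\RR^n)}^2+\tau^{2\alpha}\|u\|_{L^2(\RR^n)}^2 .$$
Thus $E_1^{1/2}$ is a norm on the Bessel potential space $H^{\alpha,2}$. The subject of this paper is the class of real distributions $V$ on $\Om$ such that
\begin{equation}\label{one}
\pair{u^2}\leq C\,E_\tau(u)\qquad\text{for all } u\in C_c^\infty(\Om).
\end{equation}
There is no absolute value on the left. Inequality \eqref{one} says that the Schr\"odinger operator $(-\Delta)^\alpha-C^{-1}V$, with Dirichlet conditions, is bounded from below by $-\tau^{2\alpha}$.

Suppose for a moment that $\Om=\RR^n$, $\tau=1$, and $V$ is a nonnegative measure. Then \eqref{one} is the trace inequality. By the theorem of Maz'ya, Adams and Dahlberg it holds if and only if $V$ is dominated on compact sets by a multiple of the Bessel capacity ${\rm Cap}_{\alpha,2}$ (see \cite{AH,MS}). The choice $V=|f|^p$ leads to the Sobolev multiplier type spaces $M^{\alpha,2}_p$, whose preduals were described by Ooi and Phuc \cite{OP1}; see also \cite{OP2,Ooi}. These spaces are lattices. Applied to a potential of variable sign, their theory sees neither the oscillation of $V$ nor the effect of its negative part.

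Two kinds of results are available when $V$ changes sign. Maz'ya and Verbitsky characterized the inequality with $|\pair{u^2}|$ on the left for $\alpha=1$ and $\alpha=1/2$, by reducing it to a trace inequality \cite{MV1,MV2}. That inequality is much more restrictive than \eqref{one}, which holds for instance for every $V\leq0$. For \eqref{one} itself with $\alpha=1$ and $\tau=0$ there is the criterion of Jacobi and Allegretto--Piepenbrink type: a positive multiple of $V$ must be dominated by ${\rm div}\,\Gamma-|\Gamma|^2$ for some vector field $\Gamma\in L^2_{\rm loc}$ (see \cite{JMV,MV3} for distributional $V$). Here $\Gamma$ comes from the logarithmic gradient of a positive solution, so the argument rests on the maximum principle. For $\alpha>1$ there is no maximum principle and ground states may change sign. Ordinary differential operators can be treated by matrix Riccati equations \cite{Rei}, but we know of no earlier criterion for \eqref{one} with general $V$ when $\alpha>1$ and $n\geq2$.

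Our goal is to give such a criterion for all $\alpha$, $n$, $\Om$ and $V$, and to estimate the whole negative spectrum by the same means. Throughout the paper
$$k=\lfloor\alpha\rfloor+1,\qquad L=2k+3,$$
and $\PP$ is the space of real polynomials on $\RR^n$ of degree less than $k$. We always assume that $V$ has order at most $k$, so that it acts on $C_c^k(\Om)$. This is no restriction, since it follows from \eqref{one} (Lemma \ref{order}).

For $j\in\ZZ$ let $\DD_j$ be the family of dyadic cubes $Q=x_Q+[0,2^{-j})^n$, $x_Q\in2^{-j}\ZZ^n$. We call $j$ the generation of $Q$ and write $\ell(Q)=2^{-j}$. The family of all dyadic cubes with $\tau\ell(Q)\leq1$ is denoted by $\DD(\tau)$. Let $b$ be the $L$-fold convolution of $\chi_{[0,1]}$, and for $Q\in\DD_j$ set
$$\vp_Q(x)=\prod_{i=1}^n b\big(2^j(x-x_Q)_i\big),\qquad Q^*={\rm supp}(\vp_Q)=x_Q+[0,L2^{-j}]^n .$$
These B-splines satisfy the refinement equation
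\begin{equation}\label{refine}
\vp_Q=\sum_{R\in\DD_{j+1}}a(Q,R)\,\vp_R,\qquad a(Q,R)=\prod_{i=1}^n2^{1-L}\binom{L}{m_i},
\end{equation}
where $m=2^{j+1}(x_R-x_Q)$. To each cube we attach two quadratic forms on $\PP$,
$$\|P\|_Q^2=\ell(Q)^{-2\alpha}\int P^2\vp_Q\,dx,\qquad V_Q(P)=\pair{\vp_QP^2},$$
the second one only if $Q^*\subset\Om$. Finally, for a quadratic form $A\leq\frac12\|\cdot\|_Q^2$ on $\PP$ we define
\begin{equation}\label{Phi}
\Phi_Q(A)(P)=\max_{P'\in\PP}\big\{A(P')-\|P'-P\|_Q^2\big\}.
\end{equation}
In a basis that is orthonormal for $\|\cdot\|_Q$, this is the matrix $A(I-A)^{-1}$.

Our first result is the following criterion.

\begin{theorem}\label{criterion}
Let $\alpha>0$ and $\tau\geq0$. Consider the following condition.

{\rm (R)} There are quadratic forms $Y_Q$ on $\PP$, $Q\in\DD(\tau)$, such that
\begin{equation}\label{riccati}
\sum_Ra(Q,R)\,\Phi_R(Y_R)\leq Y_Q\leq\tfrac12\|\cdot\|_Q^2,
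\end{equation}
and $V_Q\leq Y_Q$ whenever $Q^*\subset\Om$.

There is a constant $K=K(n,\alpha)$ such that \eqref{one} with $C=1/K$ implies {\rm (R)}, and {\rm (R)} implies \eqref{one} with $C=K$. In particular, $V$ satisfies \eqref{one} for some $C$ if and only if $\epsilon V$ satisfies {\rm (R)} for some $\epsilon>0$.
\end{theorem}

For $\alpha<1$ the forms are numbers, and (R) reads
$$2^{2\alpha-n}\sum_Ra(Q,R)\frac{y_R}{1-y_R}\leq y_Q\leq\frac12,\qquad y_Q\geq\ell(Q)^{2\alpha-n}\pair{\vp_Q}\ \text{ if } Q^*\subset\Om .$$
In general (R) is a Riccati inequality for matrices whose size depends only on $n$ and $\alpha$. It obeys a comparison principle, although $(-\Delta)^\alpha$ need not. Its least solution can be computed from the moments $V_Q$ by passing from small cubes to large ones. The next definition describes this computation, and also says how to continue when the upper bound in \eqref{riccati} is violated.

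\begin{definition}\label{recursion}
Fix $J\in\ZZ$. Forms $A_Q=A_Q^J$ and $B_Q=B_Q^J$ are defined for $Q\in\DD_j$, successively for $j=J,J-1,\dots$, as follows.

{\rm (a)} If $j=J$, then $A_Q=V_Q$ when $Q^*\subset\Om$ and $A_Q=0$ otherwise. If $j<J$, then $A_Q=\sum_Ra(Q,R)B_R$.

{\rm (b)} The cube $Q$ is \emph{critical} if $A_Q(P)>\frac12\|P\|_Q^2$ for some $P\in\PP$. It is \emph{blocked} if $Q^*$ meets $S^*$ for some critical $S\in\DD_j$, or if $j=J$ and $Q^*\not\subset\Om$.

{\rm (c)} If $Q$ is blocked, then $B_Q=-\|\cdot\|_Q^2$. Otherwise $B_Q=\Phi_Q(A_Q)$.

We write $\mathcal{C}_J(V)$ for the set of critical cubes, and $\nu_{\tau,J}(V)$ for the number of those that belong to $\DD(\tau)$.
\end{definition}

Critical cubes play the part of conjugate points in Sturm's theory. Let $\cN_\tau(V)$ be the supremum of the dimensions of the subspaces of $C_c^\infty(\Om)$ whose nonzero elements all satisfy
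\begin{equation}\label{neg}
\pair{u^2}>E_\tau(u).
\end{equation}
When the form of $(-\Delta)^\alpha-V$ is semibounded and closable, $\cN_\tau(V)$ is the dimension of the spectral subspace of $(-\infty,-\tau^{2\alpha})$.

\begin{theorem}\label{count}
Let $\alpha>0$. There is a constant $K=K(n,\alpha)$ such that, for all $\Om$, $V$ and $\tau\geq0$,
$$K^{-1}\cN_\tau(V/K)\leq\liminf_{J\to\infty}\nu_{\tau,J}(V)\leq\sup_J\nu_{\tau,J}(V)\leq K\,\cN_\tau(KV).$$
\end{theorem}

So a critical cube $Q$ accounts, up to constants, for one eigenvalue of size $-\ell(Q)^{-2\alpha}$. For $\gamma>0$ put $\Lambda_\gamma(V)=\int_0^\infty\cN_\tau(V)\,d(\tau^{2\alpha\gamma})$. If the negative spectrum consists of eigenvalues $\lambda_i$, this is $\sum_i|\lambda_i|^\gamma$. Integration in $\tau$ and Fatou's lemma give the two-sided Lieb--Thirring bounds
\begin{equation}\label{LT}
\begin{split}
\Lambda_\gamma(V/K)&\leq K\liminf_{J\to\infty}\sum_{Q\in\mathcal{C}_J(V)}\ell(Q)^{-2\alpha\gamma},\\
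\Lambda_\gamma(KV)&\geq K^{-1}\sup_J\sum_{Q\in\mathcal{C}_J(V)}\ell(Q)^{-2\alpha\gamma}.
\end{split}
\end{equation}

The program of estimating eigenvalues by counting cubes, at the price of a change in the coupling constant, is due to Fefferman and Phong \cite{Fef}. For $V\geq0$ and $\alpha=1$, matching upper and lower bounds were obtained by Kerman and Sawyer \cite{KS}. For $\alpha=1$ and potentials of variable sign satisfying Kato type conditions, two-sided bounds in terms of the landscape function are given in \cite{BFS}. In Theorem \ref{count} the constant depends neither on $V$ nor on $\Om$.

We next state two consequences in which the recursion does not appear. Let $\cM_\tau(V)$ be the supremum of the cardinalities of families in $C_c^\infty(\Om)$ whose members have pairwise disjoint supports and satisfy \eqref{neg}. Such families are the usual source of lower bounds for $\cN_\tau$ (see \cite{GNY}). It turns out that they always detect a fixed proportion of the negative spectrum.

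\begin{theorem}\label{disjoint}
Let $\alpha>0$. There is a constant $K=K(n,\alpha)$ such that, for all $\Om$, $V$ and $\tau\geq0$,
$$\cM_\tau(V/K)\leq\cN_\tau(V)\leq K\,\cM_\tau(KV).$$
\end{theorem}

The second consequence is a family of reverse Lieb--Thirring and Cwikel--Lieb--Rozenblum inequalities.

\begin{theorem}\label{reverse}
Let $V$ be a bounded real function supported in a ball of radius $r$, with $\int V\,dx>0$. Let $\lambda_i$ be the negative eigenvalues of $(-\Delta)^\alpha-V$ in $L^2(\RR^n)$, and let $N$ be their number. Then, with $c=c(n,\alpha)>0$,
\begin{align*}
\sum_i|\lambda_i|^{1-\frac{n}{2\alpha}}&\geq c\int V\,dx&&\text{if } n<2\alpha,\\
N&\geq c\int V\,dx&&\text{if } n=2\alpha,\\
1+N&\geq c\Big(r^{2\alpha-n}\int V\,dx\Big)^{\frac{n}{2\alpha}}&&\text{if } n>2\alpha.
\end{align*}
\end{theorem}

For $n=\alpha=1$ this is the inequality of Glaser, Grosse and Martin \cite{GGM} and Schmincke \cite{Sch}, who have the sharp constant. For $V\geq0$, bounds of this type for higher order operators can be found in \cite{NW,GNY}. For $\alpha=1$ the sign restriction was removed, on compact manifolds, by Grigor'yan, Nadirashvili and Sire \cite{GNS}.

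The upper bound for $\cN_\tau$ in Theorem \ref{count} comes from piecewise polynomial approximation, in the tradition of Birman and Solomyak \cite{BS}. The main point is the lower bound. We read the recursion as the Bellman equation of a quadratic control problem, whose optimal control yields a nonnegative spline $\rho$ with $\pair{\rho}$ large. If $V\geq0$, any $u$ of small energy with $u^2\geq\rho$ is a good test function; majorants of this kind are what the capacitary norms of \cite{OP1} measure. If $V$ changes sign, majorants and approximations are of no use, and $\sqrt\rho$ is in general not smooth enough. We show instead that $\rho$ is \emph{exactly} a sum of squares of functions whose total energy is bounded by the cost of the control (Theorem \ref{sos}). These functions are martingale differences for a measure that depends on the point $x$. The Jackson and Bernstein estimates that we use along the way are standard in spline approximation (see \cite{DP}).

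The method has two limitations. It is tied to the exponent $2$, and does not treat $\pair{|u|^s}$ for $s\neq2$. Like the capacitary criterion, it determines the best $C$ in \eqref{one} only up to a factor. On the other hand it applies to matrix potentials, as explained in Section \ref{matrix}.

\vspace{.2in}
\noindent{\bf Notation.} Functions are real valued except in Section \ref{matrix}, and $\|\cdot\|_2$ is the norm of $L^2(\RR^n)$. We use $\|f\|_Q$ also for $f\in L^2_{\rm loc}$. From now on $C$ and $c$ denote positive constants that depend only on $n$ and $\alpha$, unless stated otherwise.

\section{Preliminaries}

\subsection{Splines}
The following properties of $b$ are classical (see \cite[Chapter 4]{Chu}). It is of class $C^{2k+1}$, positive on $(0,L)$ and zero elsewhere. It is a polynomial of degree at most $2k+2$ between consecutive integers, $b(L-t)=b(t)$, and
\begin{equation}\label{end}
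b(t)=t^{2k+2}/(2k+2)!\qquad\text{for } 0\leq t\leq1.
\end{equation}
Its integral and the sum of its integer translates are equal to $1$. These facts and \eqref{refine} give
\begin{equation}\label{basic}
\sum_{Q\in\DD_j}\vp_Q=1,\qquad\sum_Qa(Q,R)=1,\qquad R^*\subset Q^*\ \text{ if } a(Q,R)>0,
\end{equation}
and
\begin{equation}\label{norms}
\sum_Ra(Q,R)\|f\|_R^2=4^\alpha\|f\|_Q^2,\qquad\|1\|_Q^2=\ell(Q)^{n-2\alpha}.
\end{equation}

We shall divide by $\vp_Q$, so we need to know precisely how it vanishes.

\begin{lemma}\label{factor}
Let $Q\in\DD_i$, and let $I\subset Q^*$ be the closure of a cube in $\DD_j$, $j\geq i$. Let $m_{Q,I}(x)$ be the product of ${\rm dist}(x,H)^{k+1}$ over the hyperplanes $H$ that contain both a face of $Q^*$ and a face of $I$. Then $\vp_Q=m_{Q,I}^2\psi_{Q,I}$ on $I$, where $\psi_{Q,I}$ is a polynomial of degree at most $n(2k+2)$ that is positive on $I$, and
$$|\partial^\beta\psi_{Q,I}|\leq C\,2^{j|\beta|}\psi_{Q,I}\quad\text{on } I,\qquad|\beta|\leq k.$$
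Moreover, if $R\in\DD_j$ and $R^*\subset Q^*$, then the polynomial $m_{Q,I}^2$ divides the polynomial $\vp_R|_I$.
\end{lemma}

\begin{proof}
For the first statement, scaling and the product structure reduce matters to $n=1$, $\vp_Q=b$, and a dyadic interval $I\subset[0,L]$ of length $h\leq1$. If $I$ contains $0$ or $L$, then $\psi_{Q,I}$ is constant by \eqref{end}. Otherwise $\psi_{Q,I}=b|_I$, and $\delta(t)=\min\{t,L-t,1\}\geq h$ on $I$. We have $|b^{(l)}|\leq C\delta^{-l}b$ for $l\leq k$, by \eqref{end} on the two extreme unit intervals and by positivity on $[1,L-1]$. This proves the estimate.

For the last statement, either $\vp_R=0$ on $I$ or $I\subset R^*\subset Q^*$. In the second case each hyperplane that occurs in $m_{Q,I}$ also occurs in $m_{R,I}$, and we apply the first statement to $R$.
\end{proof}

\begin{lemma}\label{taylor}
Let $u\in C_c^\infty(\RR^n)$, and let $T_yu\in\PP$ be its Taylor polynomial of degree $k-1$ at $y$. Then $\sum_{Q\in\DD_J}\vp_Q\,(T_{x_Q}u)^2\to u^2$ in $C^k(\RR^n)$ as $J\to\infty$.
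\end{lemma}

\begin{proof}
Write $(T_yu(x))^2=\sum_\beta f_\beta(y)x^\beta$, a finite sum with $f_\beta\in C_c^\infty$. Since $u(x)^2=\sum_\beta f_\beta(x)x^\beta$, it is enough to show that $\sum_{Q\in\DD_J}f(x_Q)\vp_Q\to f$ in $C^k$ for $f\in C_c^\infty$. We have $b'(t)=\tilde b(t)-\tilde b(t-1)$, where $\tilde b$ is the B-spline with one convolution factor fewer. By summation by parts, a derivative of order at most $k$ of the sum is a sum of the same kind, with B-splines of lower order and with the corresponding difference quotient of $f$, of step $2^{-J}$, in place of $f$. Those splines again form a partition of unity, with supports of diameter at most $C2^{-J}$. Uniform convergence follows.
\end{proof}

\subsection{The energy $E_\tau$}
All three parts of the next lemma use $0<\alpha<k$.

\begin{lemma}\label{energy}
{\rm (i)} For $u\in C_c^\infty(\RR^n)$ we have
$$\sum_{j\in\ZZ}\sum_{Q\in\DD_j}\min_{P\in\PP}\|u-P\|_Q^2\leq C\,E_0(u).$$

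{\rm (ii)} If $v_j\in C_c^k(\RR^n)$ and $\|\nabla^kv_j\|_2\leq M2^{jk}\|v_j\|_2$ for $j_0\leq j\leq J$, then
$$E_{2^{j_0}}\Big(\sum_jv_j\Big)\leq C(1+M^2)\sum_j4^{j\alpha}\|v_j\|_2^2 .$$

{\rm (iii)} If $u_1,\dots,u_m\in C_c^\infty(\RR^n)$ have pairwise disjoint supports, then
$$E_\tau\Big(\sum_iu_i\Big)\leq(k+1)\sum_iE_\tau(u_i).$$
\end{lemma}

\begin{proof}
(i) Fix $j$ and write $u=v+w$, where $\hat v=\hat u\,\chi_{\{|\xi|\leq2^j\}}$. We apply Poincar\'e's inequality to $v$ on the cubes $Q^*$, which have bounded overlap. The sum over $\DD_j$ is then at most
$$C4^{j\alpha}\big(4^{-jk}\|\nabla^kv\|_2^2+\|w\|_2^2\big)\leq C\int4^{j\alpha}\min\{|2^{-j}\xi|^{2k},1\}|\hat u|^2d\xi .$$
Summation in $j$ gives (i).

(ii) Let $w_j(\xi)=4^{j\alpha}(1+|2^{-j}\xi|^{2k})$. Then $\sum_{j\geq j_0}w_j^{-1}\leq C(4^{j_0\alpha}+|\xi|^{2\alpha})^{-1}$. By the Cauchy--Schwarz inequality,
$$(4^{j_0\alpha}+|\xi|^{2\alpha})\Big|\sum_j\hat v_j\Big|^2\leq C\sum_jw_j|\hat v_j|^2,$$
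and we integrate in $\xi$.

(iii) Let $\Delta_h^k$ be the $k$-th difference with step $h$. By Plancherel's theorem,
$$E_0(u)=c\iint|\Delta_h^ku(x)|^2|h|^{-n-2\alpha}\,dx\,dh .$$
For fixed $x$ and $h$, at most $k+1$ of the numbers $\Delta_h^ku_i(x)$ are nonzero. The Cauchy--Schwarz inequality and the orthogonality of the $u_i$ in $L^2$ finish the proof.
\end{proof}

\subsection{The map $\Phi_Q$ and the order of $V$}
Let $A\leq\frac12\|\cdot\|_Q^2$, and diagonalize $A$ in a basis that is orthonormal for $\|\cdot\|_Q$. The maximum in \eqref{Phi} is attained only at $P'=(I-A)^{-1}P$; in particular $P'=0$ if $P=0$. An eigenvalue $t\leq\frac12$ of $A$ becomes the eigenvalue $t/(1-t)$ of $\Phi_Q(A)$. Hence $\Phi_Q$ is continuous and
\begin{equation}\label{Phibounds}
A\leq\Phi_Q(A),\qquad-\|\cdot\|_Q^2\leq\Phi_Q(A)\leq\|\cdot\|_Q^2 .
\end{equation}
It is clear from \eqref{Phi} that $\Phi_Q$ is nondecreasing. Note also that critical cubes are blocked, so that step (c) of Definition \ref{recursion} makes sense.

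\begin{lemma}\label{order}
A real distribution that satisfies \eqref{one} has order at most $k$.
\end{lemma}

\begin{proof}
Let $F\subset\Om$ be compact, and fix $\chi\in C_c^\infty(\Om)$ with $\chi=1$ on $F$. Let $f$ be smooth and supported in $F$, with $\|f\|_{C^k}\leq\frac12$. The functions $u_\pm=\chi\sqrt{1\pm f}$ satisfy $u_\pm^2=\chi^2\pm f$, and $E_\tau(u_\pm)$ is bounded independently of $f$. By \eqref{one}, so is $|\pair{f}|$.
\end{proof}

\section{Sums of squares}

Fix $j_0\leq J$ and a cube $S\in\DD_{j_0}$. For $j_0\leq j\leq J$ let $\TT_j$ be the set of paths
$$\om=(Q_{j_0},\dots,Q_j),\qquad Q_{j_0}=S,\quad Q_i\in\DD_i,\quad a(\om):=\prod_{i=j_0+1}^{j}a(Q_{i-1},Q_i)>0 .$$
We write $Q(\om)=Q_j$. The union $\TT$ of the sets $\TT_j$ is a finite tree. Its root is $o=(S)$, with $a(o)=1$, and the parent $\hat\om$ of a path $\om\neq o$ is obtained by deleting the last cube. We write $\eta\succeq\om$ if $\eta$ equals or extends $\om$. Set
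$$\vp_\om=a(\om)\,\vp_{Q(\om)}.$$
By \eqref{refine}, if $\om\notin\TT_J$ then
\begin{equation}\label{tree}
\vp_\om=\sum_{\eta:\ \hat\eta=\om}\vp_\eta .
\end{equation}

\begin{theorem}\label{sos}
Let $P_\om\in\PP$ be given for $\om\in\TT$. Put $\Delta_o=P_o$, and $\Delta_\om=P_\om-P_{\hat\om}$ for $\om\neq o$. There are functions $u_\om\in C_c^k(\RR^n)$, $\om\in\TT$, depending linearly on the family $(P_\eta)$, such that
\begin{equation}\label{sos1}
\sum_{\om\in\TT}u_\om^2=\sum_{\eta\in\TT_J}\vp_\eta P_\eta^2\qquad\text{on }\RR^n,
\end{equation}
and
\begin{equation}\label{sos2}
\sum_{\om\in\TT}E_{1/\ell(S)}(u_\om)\leq C\sum_{\om\in\TT}a(\om)\|\Delta_\om\|_{Q(\om)}^2 .
\end{equation}
\end{theorem}

What matters here is that $C$ does not depend on the depth $J-j_0$.

\begin{proof}
Fix $x\in\RR^n$. For a function $F:\TT_J\to\RR$ and a path $\om$ with $\vp_\om(x)>0$, define the average
$$M_\om F=\frac1{\vp_\om(x)}\sum_{\eta\in\TT_J,\ \eta\succeq\om}\vp_\eta(x)F(\eta).$$
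By \eqref{tree} we have $\vp_{\hat\om}\geq\vp_\om$, so we may set
$$U_\om F=\vp_\om(x)^{1/2}\,(M_\om F-M_{\hat\om}F),$$
where the last term is omitted for $\om=o$. If $\vp_\om(x)=0$ we set $U_\om F=0$. By \eqref{tree} again, $M_\om F$ is the mean of the numbers $M_\eta F$, $\hat\eta=\om$, with weights $\vp_\eta(x)$. Therefore
$$\sum_{\hat\eta=\om}\vp_\eta(x)(M_\eta F)^2=\vp_\om(x)(M_\om F)^2+\sum_{\hat\eta=\om}(U_\eta F)^2,$$
terms of weight zero being omitted. Summing over the tree we obtain
\begin{equation}\label{pyth}
\sum_{\om\in\TT}(U_\om F)^2=\sum_{\eta\in\TT_J}\vp_\eta(x)F(\eta)^2 .
\end{equation}

We define $u_\om(x)=U_\om F$ with $F(\eta)=P_\eta(x)$. Then \eqref{sos1} is \eqref{pyth}. Let $\eta|j$ be the initial part of $\eta$ that lies in $\TT_j$. We have $F=\sum_{j=j_0}^JF_j$, where $F_j(\eta)=\Delta_{\eta|j}(x)$. Accordingly,
$$u_\om=\sum_{j=j_0}^Ju_{\om,j},\qquad u_{\om,j}(x)=U_\om F_j .$$
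Applying \eqref{pyth} to $F_j$, using \eqref{tree}, and integrating in $x$, we get
\begin{equation}\label{level}
4^{j\alpha}\sum_{\om\in\TT}\|u_{\om,j}\|_2^2=4^{j\alpha}\sum_{\eta\in\TT_j}\int\vp_\eta\Delta_\eta^2\,dx=\sum_{\eta\in\TT_j}a(\eta)\|\Delta_\eta\|_{Q(\eta)}^2 .
\end{equation}

We claim that, for all $\om$ and $j$,
\begin{equation}\label{bern}
u_{\om,j}\in C_c^k(\RR^n)\qquad\text{and}\qquad\|\nabla^ku_{\om,j}\|_2\leq C\,2^{jk}\|u_{\om,j}\|_2 .
\end{equation}
Granting this, we apply Lemma \ref{energy}(ii) to each $u_\om$ and sum over $\om$. In view of \eqref{level}, the result is \eqref{sos2}.

It remains to prove \eqref{bern}. Let $\om\in\TT_i$. If $i>j$, then $F_j$ is constant on the leaves that extend $\hat\om$, and so $u_{\om,j}=0$. Let $i\leq j$, and put $Q=Q(\om)$ and $Q'=Q(\hat\om)$. In the interior of $Q^*$ we have
\begin{equation}\label{mean}
M_\om F_j=\frac1{\vp_\om}\sum_{\eta\in\TT_j,\ \eta\succeq\om}\vp_\eta\Delta_\eta,
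\end{equation}
and the same formula holds for $\hat\om$. Hence $u_{\om,j}$ is of class $C^k$ in the interior of $Q^*$. It vanishes elsewhere.

Let $I\subset Q^*$ be the closure of a cube in $\DD_j$. Every $\eta$ in \eqref{mean} satisfies $Q(\eta)^*\subset Q^*$. By Lemma \ref{factor}, the factor $m_{Q,I}^2$ therefore cancels in \eqref{mean}, and $M_\om F_j=p_1/\psi_{Q,I}$ in the interior of $I$, for a polynomial $p_1$ of degree at most $C$. Since $I\subset(Q')^*$, we have in the same way $M_{\hat\om}F_j=p_2/\psi_{Q',I}$. For $\om=o$ we take $p_2=0$ and $\psi_{Q',I}=1$. Thus $u_{\om,j}=g\,p$ on $I$, where
$$g=\psi_{Q,I}^{-1/2}\,\psi_{Q',I}^{-1},\qquad p=a(\om)^{1/2}\,m_{Q,I}\,(p_1\psi_{Q',I}-p_2\psi_{Q,I}).$$
Here $p$ is a polynomial of degree at most $C$, and $g$ is smooth and positive on $I$.

Because of the factor $m_{Q,I}$, all derivatives of $gp$ of order at most $k$ vanish on $I\cap\partial Q^*$. This holds for every $I$, so $u_{\om,j}\in C_c^k(\RR^n)$. By Lemma \ref{factor} and the chain rule, $|\partial^\beta g|\leq C2^{j|\beta|}g$ on $I$ for $|\beta|\leq k$. In particular $\max_Ig\leq C\min_Ig$. By scaling and the equivalence of norms on polynomials of bounded degree, $\|\partial^\beta p\|_{L^2(I)}\leq C2^{j|\beta|}\|p\|_{L^2(I)}$. Leibniz's rule now gives
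$$\|\nabla^k(gp)\|_{L^2(I)}\leq C\,2^{jk}\max_Ig\ \|p\|_{L^2(I)}\leq C\,2^{jk}\|gp\|_{L^2(I)} .$$
Squaring and summing over $I$ proves \eqref{bern}, and with it the theorem.
\end{proof}

\section{Proof of Theorems \ref{count} and \ref{disjoint}}

We first show that every critical cube carries a test function of its own.

\begin{proposition}\label{lower}
There is a constant $K_1=K_1(n,\alpha)$ such that
$$\nu_{\tau,J}(V)\leq(L+1)^n\,\cM_\tau(K_1V)\qquad\text{for all } J\in\ZZ,\ \tau\geq0 .$$
\end{proposition}

\begin{proof}
Let $S\in\DD(\tau)$ be a critical cube, and let $\TT$ be the tree of paths from $S$ to generation $J$. Choose $P_o\in\PP$ with $A_S(P_o)>\frac12\|P_o\|_S^2$. We define $P_\om$ for $\om\neq o$ inductively. Let $R=Q(\om)$. If $R$ is blocked, we put $P_\om=0$. Otherwise, $P_\om$ is the maximizer in the definition of $\Phi_R(A_R)(P_{\hat\om})$. In both cases
$$B_R(P_{\hat\om})=A_R(P_\om)-\|P_\om-P_{\hat\om}\|_R^2,$$
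and $P_{\hat\om}=0$ implies $P_\om=0$. Inserting this identity repeatedly in $A_Q=\sum_Ra(Q,R)B_R$, we find, in the notation of Theorem \ref{sos},
\begin{equation}\label{bellman}
A_S(P_o)=\sum_{\eta\in\TT_J}a(\eta)A_{Q(\eta)}(P_\eta)-\sum_{\om\neq o}a(\om)\|\Delta_\om\|_{Q(\om)}^2 .
\end{equation}

Let $\rho=\sum_{\eta\in\TT_J}\vp_\eta P_\eta^2$, and consider a leaf $\eta$ with $P_\eta\neq0$. No cube of $\eta$ other than $S$ is blocked. It follows that $Q(\eta)^*\subset\Om$; if $S\in\DD_J$, this holds because $S$ is critical. Next, let $T$ be a critical cube with $\ell(T)<\ell(S)$, and let $R$ be the cube of $\eta$ in the generation of $T$. Since $R$ is not blocked, $T^*$ is disjoint from $R^*\supset Q(\eta)^*$. We conclude that
\begin{equation}\label{support}
{\rm supp}(\rho)\subset S^*\cap\Om,\qquad{\rm supp}(\rho)\cap T^*=\emptyset\ \text{ if } T\in\mathcal{C}_J(V),\ \ell(T)<\ell(S).
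\end{equation}

The first sum in \eqref{bellman} equals $\pair{\rho}$. Let $u_\om$ be the functions of Theorem \ref{sos}. Their supports lie in that of $\rho$, by \eqref{sos1}. Using \eqref{bellman}, \eqref{sos2} and $\tau\leq1/\ell(S)$, we get
$$\sum_\om\pair{u_\om^2}=\pair{\rho}>\frac12\sum_\om a(\om)\|\Delta_\om\|_{Q(\om)}^2\geq\frac1{K_1}\sum_\om E_\tau(u_\om).$$
Hence one of these functions, which we call $u_S$, satisfies
\begin{equation}\label{uS}
K_1\pair{u_S^2}>E_\tau(u_S).
\end{equation}

Now take any $m$ critical cubes in $\DD(\tau)$. For at least $m(L+1)^{-n}$ of them, the integer vectors $x_S/\ell(S)$ are congruent modulo $L+1$. We keep only these. If two of them, $S$ and $T$, are of the same generation, then $S^*\cap T^*=\emptyset$. Together with \eqref{support}, this shows that the corresponding functions $u_S$ have pairwise disjoint compact supports in $\Om$. Their mollifications converge in $C^k$. So a sufficiently fine mollification preserves both this property and \eqref{uS}, and $\cM_\tau(K_1V)\geq m(L+1)^{-n}$.
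\end{proof}

For the opposite bound we impose a bounded number of linear conditions near each critical cube.

\begin{proposition}\label{upper}
Let $d=(2L+1)^n\dim\PP$. There is a constant $K_2=K_2(n,\alpha)$ such that
$$\cN_\tau(V/K_2)\leq d\,\liminf_{J\to\infty}\nu_{\tau,J}(V)\qquad\text{for all }\tau\geq0 .$$
\end{proposition}

\begin{proof}
The constant $K_2$ is fixed in \eqref{cost} below. Suppose that the assertion fails. Then there is a finite dimensional space $X\subset C_c^\infty(\Om)$ such that
\begin{equation}\label{X}
\pair{u^2}>K_2E_\tau(u)\qquad\text{for } u\in X\setminus\{0\},
\end{equation}
and $\dim X>d\,\nu_{\tau,J}(V)$ for arbitrarily large $J$. If $\tau=0$, both properties persist for small positive $\tau$. So we may assume that $\tau>0$. Choose $j_0$ with $\tau\leq2^{j_0}<2\tau$.

Let $J>j_0$ and $u\in X$. For $Q\in\DD_J$ put $P_Q=T_{x_Q}u$. For $Q\in\DD_j$, $j_0\leq j<J$, let $P_Q$ be the orthogonal projection of $u$ onto $\PP$ with respect to $\|\cdot\|_Q$. These polynomials depend linearly on $u$, and they vanish unless $Q^*$ meets the support of $u$. We take $J$ so large that, for all $u\in X$, we have $P_Q=0$ whenever $Q\in\DD_J$ and $Q^*\not\subset\Om$. By Lemma \ref{taylor}, and by Taylor's formula and $k>\alpha$,
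\begin{equation}\label{limits}
\sum_{Q\in\DD_J}A_Q(P_Q)\to\pair{u^2},\qquad\epsilon_J(u):=\sum_{Q\in\DD_J}\|u-P_Q\|_Q^2\to0
\end{equation}
as $J\to\infty$. These are quadratic forms on $X$, so the convergence is uniform on the unit sphere of $X$.

We have $\|P_R-P_Q\|_R^2\leq2\|u-P_R\|_R^2+2\|u-P_Q\|_R^2$, and $\|P_Q\|_Q\leq\|u\|_Q$ for $Q\in\DD_{j_0}$. Hence \eqref{basic}, \eqref{norms} and Lemma \ref{energy}(i) give
\begin{equation}\label{cost}
\sum_{Q\in\DD_{j_0}}\|P_Q\|_Q^2+\sum_{j=j_0}^{J-1}\sum_{Q\in\DD_j}\sum_Ra(Q,R)\|P_R-P_Q\|_R^2\leq K_2E_\tau(u)+2\epsilon_J(u),
\end{equation}
with $K_2=K_2(n,\alpha)$.

Each critical cube blocks $(2L+1)^n$ cubes. So if $\dim X>d\,\nu_{\tau,J}(V)$, there is a function $u=u_J\in X$ with $\|u\|_2=1$ such that $P_R=0$ for all blocked cubes $R$ of the generations $j_0,\dots,J$. For this $u$, every cube $R$ of these generations, and every $P\in\PP$,
$$A_R(P_R)\leq B_R(P)+\|P_R-P\|_R^2 .$$
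Indeed, both sides vanish if $R$ is blocked, and otherwise this is \eqref{Phi}. We take $P=P_Q$, multiply by $a(Q,R)$, and sum. For $j_0\leq j<J$ we obtain
$$\sum_{R\in\DD_{j+1}}A_R(P_R)\leq\sum_{Q\in\DD_j}A_Q(P_Q)+\sum_{Q\in\DD_j}\sum_Ra(Q,R)\|P_R-P_Q\|_R^2 .$$
For $Q\in\DD_{j_0}$ we have $A_Q(P_Q)\leq\frac12\|P_Q\|_Q^2$, since $P_Q=0$ if $Q$ is critical. Adding these inequalities and using \eqref{cost}, we arrive at
$$\sum_{Q\in\DD_J}A_Q(P_Q)\leq K_2E_\tau(u_J)+2\epsilon_J(u_J).$$
A subsequence of the $u_J$ converges to some $u\in X\setminus\{0\}$. By \eqref{limits}, $\pair{u^2}\leq K_2E_\tau(u)$. This contradicts \eqref{X}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{count} and \ref{disjoint}]
Suppose that $u_1,\dots,u_m$ have disjoint supports and satisfy \eqref{neg}. For $u=\sum_it_iu_i\neq0$, Lemma \ref{energy}(iii) gives
$$E_\tau(u)\leq(k+1)\sum_it_i^2E_\tau(u_i)<(k+1)\pair{u^2}.$$
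Thus $\cM_\tau(V)\leq\cN_\tau((k+1)V)$. Both theorems follow from this inequality and Propositions \ref{lower} and \ref{upper}, applied to suitable multiples of $V$. A single constant $K$ can be used because $\cN_\tau(tV)$ and $\cM_\tau(tV)$ are nondecreasing in $t>0$.
\end{proof}

\section{Proof of Theorem \ref{criterion}}

\begin{lemma}\label{equiv}
Condition {\rm (R)} holds if and only if $\nu_{\tau,J}(V)=0$ for all $J$.
\end{lemma}

\begin{proof}
All cubes in this proof belong to $\DD(\tau)$. Assume (R) and fix $J$. We show by induction on $j=J,J-1,\dots$ that $\DD_j$ contains no critical cube and that $B_Q^J\leq\Phi_Q(Y_Q)$ for $Q\in\DD_j$. For $j=J$, the form $A_Q^J$ is either $V_Q\leq Y_Q$ or $0$, so no cube is critical. The form $B_Q^J$ is then either $\Phi_Q(V_Q)$ or $-\|\cdot\|_Q^2$, and both are at most $\Phi_Q(Y_Q)$. For $j<J$, the induction hypothesis and \eqref{riccati} give $A_Q^J\leq Y_Q$. So no cube of $\DD_j$ is critical or blocked, and $B_Q^J=\Phi_Q(A_Q^J)\leq\Phi_Q(Y_Q)$.

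Conversely, assume that there are no critical cubes for any $J$. If $Q\in\DD_J$ and $Q^*\subset\Om$, then by \eqref{Phibounds} and \eqref{refine},
\begin{equation}\label{mono}
A_Q^{J+1}=\sum_Ra(Q,R)\Phi_R(V_R)\geq\sum_Ra(Q,R)V_R=V_Q=A_Q^J .
\end{equation}
Hence $B_Q^{J+1}\geq B_Q^J$. The last inequality also holds if $Q^*\not\subset\Om$, since then $B_Q^J=-\|\cdot\|_Q^2$. As the maps $\Phi_Q$ are nondecreasing, it follows that for $Q\in\DD_j$ the forms $A_Q^J$, $J>j$, increase with $J$. They are bounded above by $\frac12\|\cdot\|_Q^2$, so they converge to a form $Y_Q$. By continuity of $\Phi_R$, the limits satisfy \eqref{riccati}, with equality on the left. By \eqref{mono}, $Y_Q\geq V_Q$ when $Q^*\subset\Om$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Inequality \eqref{one} with constant $t>0$ means that $\cN_\tau(V/t)=0$. The theorem therefore follows from Theorem \ref{count} and Lemma \ref{equiv}.
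\end{proof}

\section{Proof of Theorem \ref{reverse}}

\begin{proof}[Proof of Theorem \ref{reverse}]
Here $\Om=\RR^n$. Let $K$ be the constant of Theorem \ref{count}. It suffices to prove the inequalities with the eigenvalues of $(-\Delta)^\alpha-KV$ on the left, since we can then replace $V$ by $V/K$.

Take $J$ so large that $\|V\|_{L^\infty}\leq\frac124^{J\alpha}$. Then no cube of $\DD_J$ is critical. Since $B_R\leq\|\cdot\|_R^2$ for every $R$, \eqref{norms} shows that
\begin{equation}\label{Abound}
A_Q\leq4^\alpha\|\cdot\|_Q^2\qquad\text{for all } Q\in\DD_j,\ j\leq J .
\end{equation}

Let $G$ be a closed ball of radius $r$ that contains the support of $V$. We claim that $A_Q\neq0$ implies ${\rm dist}(Q^*,G)\leq L\sqrt n\,\ell(Q)$. This is clear in generation $J$. Suppose that it holds in the generation of $R$, and that $B_R\neq0$. Then $R^*$ meets $S^*$ for some $S$ of that generation with $A_S\neq0$, so that ${\rm dist}(R^*,G)\leq2L\sqrt n\,\ell(R)$. The claim follows for the next coarser generation. Consequently, at most $C(1+2^jr)^n$ cubes of $\DD_j$ have $A_Q\neq0$.

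We now follow the constant polynomial through the recursion. Let $s_j=\sum_{Q\in\DD_j}A_Q(1)$, and let $n_j$ be the number of critical cubes in $\DD_j$. By \eqref{basic}, $s_J=\int V\,dx$ and $s_{j-1}=\sum_{R\in\DD_j}B_R(1)$. If $R$ is not blocked, then $A_R(1)\leq B_R(1)$. If $R$ is blocked, then $A_R(1)-B_R(1)\leq C\ell(R)^{n-2\alpha}$ by \eqref{Abound}. Hence
$$s_j\leq s_{j-1}+C\,n_j2^{j(2\alpha-n)}.$$
We sum over $i<j\leq J$ and estimate $s_i$ by \eqref{Abound}. For every $i<J$ this gives
\begin{equation}\label{master}
\int V\,dx\leq C(1+2^ir)^n\,2^{i(2\alpha-n)}+C\sum_{j=i+1}^Jn_j2^{j(2\alpha-n)} .
\end{equation}

If $n<2\alpha$, we let $i\to-\infty$ and apply the second inequality in \eqref{LT} with $\gamma=1-n/(2\alpha)$. We get $\int V\,dx\leq C\Lambda_\gamma(KV)$, as required.

Let $n\geq2\alpha$ and $N=\cN_0(KV)$, which we may assume to be finite. By Theorem \ref{count}, $\sum_jn_j\leq KN$. Choose $i$ with $(1+N)^{1/n}\leq2^ir<2(1+N)^{1/n}$, and take $J>i$. Then \eqref{master} gives
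$$\int V\,dx\leq C(1+N)\,2^{i(2\alpha-n)}\leq C\,r^{n-2\alpha}(1+N)^{2\alpha/n}.$$
This settles the case $n>2\alpha$.

For $n=2\alpha$ it remains to see that $N\geq1$. Fix $\chi\in C_c^\infty(\RR^n)$ equal to $1$ on a ball that is centered at the origin and contains $G$. Put $u_m(x)=m^{-1}\sum_{j=-m}^{-1}\chi(2^jx)$. Then $\pair{u_m^2}=\int V\,dx>0$, whereas $E_0(u_m)=O(1/m)$ by Lemma \ref{energy}(ii). So $N\geq1$.
\end{proof}

\section{The matrix case}\label{matrix}

Let $V=(V_{lm})$ be a Hermitian $q\times q$ matrix of distributions on $\Om$ of order at most $k$. For functions with values in $\mathbb{C}^q$ we replace $\pair{u^2}$ by $\sum_{l,m}\langle V_{lm},\overline{u_l}\,u_m\rangle$, and we define $E_\tau$ and $\|\cdot\|_Q^2$ by summing over the components. The space $\PP$ now consists of $\mathbb{C}^q$-valued polynomials, the forms $V_Q$, $Y_Q$, $A_Q$ and $B_Q$ are Hermitian, and dimensions are complex.

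\begin{theorem}
In this setting Theorem \ref{criterion} holds with a constant $K=K(n,\alpha)$ that is independent of $q$. Theorem \ref{count} holds with such a constant if its leftmost term is divided by $q$.
\end{theorem}

\begin{proof}
We apply Theorem \ref{sos} to the real and imaginary parts of each component of $(P_\om)$. The functions $u_\om$ depend linearly on the data, so polarization of \eqref{sos1} gives
$$\sum_{\om\in\TT}\overline{u_{\om,l}}\,u_{\om,m}=\sum_{\eta\in\TT_J}\vp_\eta\,\overline{P_{\eta,l}}\,P_{\eta,m},$$
where now $l$ and $m$ index components. Lemma \ref{taylor} extends by polarization as well. Estimate \eqref{sos2} and Lemma \ref{energy} extend with the same constants, by summation over the components. The properties of $\Phi_Q$ used only diagonalization. With these facts, the proofs of Propositions \ref{lower} and \ref{upper} and of Lemma \ref{equiv} apply as written. The size $q$ enters only through $\dim\PP$ in Proposition \ref{upper}.
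\end{proof}

\end{document}
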